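\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\an}[1]{\langle #1\rangle}

\title[Homology of $\SL_n$ at the characteristic]{The homology of $\SL_n$ of a global field at its characteristic}
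\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a global field of characteristic $p$. We prove that $\SL_n(F)$ has the mod $p$ homology of a point, for all $n$ and in all degrees, and that so does the norm one group of every central simple $F$-algebra. The proof rests on a congruence for Hecke operators, which comes from the Chevalley--Warning theorem.
\end{abstract}

\maketitle

\section{Introduction}

Outside the range of homology stability, the homology of the special linear groups of an infinite field is largely unknown, even when the field is global. Sah \cite{Sah} recorded Lichtenbaum's remark that even $\HH_3(\SL_2(\Q),\Z)$ had not been computed. Hutchinson \cite{HutRB} later showed that the unstable groups are much larger than $K$-theory would suggest. For a global field $F$ the group $\HH_3(\SL_2(F),\Z)$ is never finitely generated, because a place with residue field of order $q_v$ contributes a cyclic group whose order is the odd part of $q_v+1$. After inverting $2$, this group has since been determined for $F=\Q$ \cite{HutQ} and studied for some imaginary quadratic fields \cite{Cor}. All of this concerns degree three.

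Suppose now that $F$ is a global field of characteristic $p$. By a theorem of Harder \cite{Har77}, the groups $\HH_i(\SL_n(F),\Z)$ with $i>0$ are torsion. They can therefore be studied one prime at a time. In this article we settle the case of the prime $p$, for every $n$ and every $i$.

Our main result (Theorem \ref{thm:main}) says that if $A$ is any central simple $F$-algebra, and $\SL_1(A)$ is its group of elements of reduced norm one, then
\[
\HH_i(\SL_1(A),\F_p)=0\qquad\text{for all } i>0 .
\]
In particular, $\HH_i(\SL_n(F),\Z)$ is a torsion group with no element of order $p$. This has the following consequences.
\begin{enumerate}
\item For every field $F$ of transcendence degree one over $\F_p$, and every $n\ge1$, the determinant induces an isomorphism
\[
\HH_\bullet(\GL_n(F),\Zp)\cong{\textstyle\bigwedge^\bullet}(F^\times\otimes\Zp).
\]
Thus, at the prime $p$, homology stability holds in all degrees from $n=1$ onwards (Corollary \ref{cor:gl}).
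\item If such a field is perfect, then $\GL_n(F)$ is $\F_p$-acyclic. This applies to the algebraic closure of $\F_p(t)$.
\item The $p$-local homology of $\SL_n(F)$ with coefficients in the Steinberg module is given in all degrees by an explicit formula (Corollary \ref{cor:st}).
\item In characteristic $2$ the results of \cite{HutRB} on $\HH_3(\SL_2(F),\Z[\frac12])$ describe the integral homology group, and Suslin's question about its coinvariants has a positive answer for these fields (Corollary \ref{cor:two}).
\end{enumerate}

Let us recall what was known at the characteristic. Quillen \cite{Qui} showed that $\GL_n(\overline{\F}_p)$ is $\F_p$-acyclic. The $K$-groups of a perfect field of characteristic $p$ are uniquely $p$-divisible in positive degrees (Kratzer \cite{Kra}, Hiller \cite{Hil}). The same is true of $K_i(F)$, $i\ge2$, for a global field $F$, by the theorems of Geisser--Levine \cite{GL} and Bass--Tate \cite{BT}. Together with homology stability \cite{Sch}, this gives our theorem for $\SL_n(F)$ when $i<n$. The methods of \cite{GKRW,ACKSS} give information beyond the stable range, but still in degrees bounded by a linear function of $n$. We know of no earlier result that determines the mod $p$ homology of $\SL_n(F)$ in all degrees, for a fixed $n\ge2$ and a field $F$ of characteristic $p$ which is not algebraic over $\F_p$.

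The usual approach to such groups is through the action of $S$-arithmetic subgroups on products of buildings. The stabilizers contain arbitrarily large finite $p$-groups, and the calculations of group homology in \cite{Wen,AB} use coefficients in which $p$ is invertible. Moreover, the quotient complexes carry cusp forms, and their homology cannot be read off directly.

We do not try to describe these quotients. We let the group act on the poset of all lattices, and construct Hecke operators $K_B$ on its chain complex modulo $p$. Each $K_B$ induces the identity on group homology. When $B$ runs through a linear system, the matrix entries of the operators $K_B$ count the elements of a finite vector space that have prescribed reduced norm. The Chevalley--Warning theorem relates these counts to the number of non-invertible elements, and the operator which counts those is zero on homology. It follows that all mod $p$ homology comes from the Tits building (Theorem \ref{thm:key}). An induction then shows that the integral homology has no $p$-torsion, and Harder's theorem finishes the proof.

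Several of the ingredients have a history. The sum over a linear system is a function field form of the zeta integral of Godement and Jacquet \cite{GJ}. Separating the simplices whose stabilizers contain $p$-torsion from the others goes back to Serre \cite{Ser} and Quillen \cite{Gra}; see also \cite{BV}. The use of finite differences to kill the homology of unipotent radicals is due to Nesterenko--Suslin \cite{NS} and Schlichting \cite{Sch}. Our congruence can be read as saying that there are no Eisenstein congruences modulo $p$, a phenomenon known for Drinfeld modular curves \cite{Pal}. No automorphic forms are used, however, except through Harder's theorem.

We prove nothing about primes other than $p$, or about fields of transcendence degree greater than one; see Remark \ref{rem:sharp}.

\section{Review of lattices}\label{sec:lat}

\subsection{Preliminaries and notation}

Until Section \ref{sec:app}, $F$ is a global field of characteristic $p$ with field of constants $\F_q$. Sheaves are on the smooth projective curve with function field $F$. Dimensions of finite vector spaces, and degrees of divisors, are taken over $\F_p$. We let $\Div$ denote the ordered group of divisors. For $B\ge0$ we put
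\[
L(B)=\{f\in F^\times\mid \dv f+B\ge0\}\cup\{0\}.
\]
Then $\dim L(B)\le\deg B+\dim\F_q$, and $\dim L(B)$ is unbounded as $B$ varies.

Homology has coefficients in $\F_p$ unless others are shown. An \emph{$i$-simplex} of a poset $Z$ is a sequence $z_0\le\dots\le z_i$. Omitting $z_j$ gives its face $\partial_j$. We let $C(Z)$ be the complex spanned over $\F_p$ by all simplices. If any two elements of $Z$ have an upper bound, then $C(Z)$ is a resolution of $\F_p$. Order-preserving maps $\alpha\le\beta$ induce homotopic chain maps, and the homotopy is equivariant if $\alpha$ and $\beta$ are. If a group $G$ acts on $Z$, then $\HH^G_\bullet(Z)$ denotes the hyperhomology of $G$ with coefficients in $C(Z)$.

Every function from $\F_p^h$ to an $\F_p$-vector space is given by a unique polynomial which is \emph{reduced}, i.e.\ of degree at most $p-1$ in each variable. Its total degree is the \emph{degree} of the function. It is at most the degree of any other polynomial representing the function.

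\begin{lem}\label{lem:poly}
Let $W$ be an $\F_p$-vector space of dimension $h$, and let $w$ be a function from $W$ to an $\F_p$-vector space.
\begin{enumerate}
\item If $\deg w<(p-1)h$, then $\sum_{x\in W}w(x)=0$.
\item Let $c\ge1$. If $\sum_{x\in W}u(x)w(x)=0$ for all $u:W\to\F_p$ of degree at most $(p-1)(h-c)$, then $\deg w<(p-1)c$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum $\sum_{x\in\F_p}x^a$ is $-1$ if $a$ is a positive multiple of $p-1$, and is $0$ otherwise. This gives (1). For (2), let $\prod x_l^{a_l}$ be a monomial of top degree in $w$, and put $u=\prod x_l^{p-1-a_l}$. For a reduced monomial $\prod x_l^{b_l}$, the sum of $u\prod x_l^{b_l}$ over $W$ vanishes unless $b_l\ge a_l$ for all $l$, and it is nonzero when $b=a$. Hence $\sum uw\ne0$. If $\deg w\ge(p-1)c$, this contradicts the hypothesis.
\end{proof}

\subsection{Lattices}

Let $D$ be a central division algebra over $F$ of degree $e$, and let $V=D^m$, a right $D$-vector space. We put
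\[
A=\End_D(V),\qquad N=me,\qquad G=\SL_1(A)=\SL_m(D).
\]
The reduced norm $\Nrd:A\to F$ is a form of degree $N$, and it vanishes exactly on the non-invertible elements. Since $F$ has no real places, $\Nrd:D^\times\to F^\times$ is surjective \cite[Chapter XI, \S3]{Wei}. Thus $A^\times/G\cong F^\times$, and conjugation makes $\HH_i(G)$ a module over $F^\times$. We write $\an f$ for the action of $f\in F^\times$. Scalars are central, so $\an{f}^N$ acts trivially.

Fix a sheaf $\cD$ of maximal orders in $D$. A \emph{lattice} is a coherent right $\cD$-submodule of the constant sheaf $V$ whose generic fibre is $V$. Sums and intersections of lattices are lattices. We let $X$ be the poset of lattices, ordered by inclusion. It is an $A^\times$-poset, and $C(X)$ is a resolution of $\F_p$.

A $\cD$-module $T$ of finite length has a \emph{length divisor} $\ell(T)=\sum_v\mathrm{length}_{\cD_v}(T_v)\cdot v$. We fix a function $\delta:X\to\Div$ such that
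\[
\delta(E')-\delta(E)=\ell(E'/E)\qquad\text{whenever }E\subset E'.
\]
It is determined by its value on one lattice. We write
\[
\Hom(E,E')=\{\varphi\in A\mid\varphi E\subset E'\}.
\]
This is a finite vector space. When $D=F$, a lattice is a vector bundle with generic fibre $F^m$, and $\delta$ is its determinant.

\begin{lem}\label{lem:lat}
\begin{enumerate}
\item $\delta(gE)=\delta(E)-\dv\,\Nrd(g)$ for $g\in A^\times$.
\item For each lattice $E$ there is a constant $c(E)$ such that, for all $E'$,
\[
\dim\Hom(E,E')\ge N\deg\big(\delta(E')-\delta(E)\big)-c(E).
\]
\item The adelic group $G(\mathbb A)$ acts transitively on each fibre of $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the local structure of maximal orders \cite{Rei}. The completion of $\cD$ at $v$ is a matrix ring $M_r(\Lambda)$, where $\Lambda$ is the valuation ring of a division algebra of degree $s=e/r$. Under Morita equivalence, a completed lattice becomes a free $\Lambda$-module of rank $mr$. The unique simple module becomes the residue field of $\Lambda$, which has degree $s$ over the residue field of $v$. The reduced norm maps a uniformizer of $\Lambda$ to a uniformizer, and it maps the units of $\Lambda$ onto the units. Statements (1) and (3) follow from the theory of elementary divisors.

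The functor $\mathcal Hom_\cD(E,-)$ is exact. Enlarging $E'$ by a simple module at $v$ raises the Euler characteristic of the vector bundle $\mathcal Hom_\cD(E,E')$ by $mrs\deg v=N\deg v$. This gives (2), with $c(E)=-\chi(\mathcal End_\cD(E))$.
\end{proof}

\subsection{Regular and singular simplices}

The \emph{type} of a simplex $\tau=(E_0\subset\dots\subset E_i)$ of $X$ is the simplex $\delta(\tau)=(\delta(E_0),\dots,\delta(E_i))$ of $\Div$. It depends only on the $G$-orbit of $\tau$. The stabilizer $G_\tau$ is finite. We call $\tau$ \emph{singular} if $p$ divides $|G_\tau|$, and \emph{regular} otherwise.

A face of a singular simplex is singular, so the singular simplices span a subcomplex $C^{\mathrm{sing}}$ of $C(X)$. We put
\[
\Cb=\big(C(X)/C^{\mathrm{sing}}\big)_G .
\]
This complex has a basis consisting of the orbits $[\tau]$ of regular simplices. The group $F^\times=A^\times/G$ acts on $C(X)_G$ and on $\Cb$. There are natural $F^\times$-equivariant maps
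\[
\HH_i(G)=\HH^G_i(X)\longrightarrow\HH_i(C(X)_G)\longrightarrow\HH_i(\Cb).
\]
We denote the image of $z\in\HH_i(G)$ in $\HH_i(\Cb)$ by $\bar z$.

\begin{lem}\label{lem:fin}
There are only finitely many $G$-orbits of regular simplices of a given type.
\end{lem}

\begin{proof}
Let $\tau=(E_j)$ be regular, and let $R=\bigcap_j\Hom(E_j,E_j)$. This is a finite $\F_q$-algebra. If $x\in R$ were nilpotent and nonzero, then $1+x$ would be a nontrivial element of $G_\tau$ of $p$-power order. So $R$ is a product of finite fields. Since $\F_q$ is algebraically closed in $F$, each factor stays a field after tensoring with $F$ over $\F_q$. Hence $R\otimes_{\F_q}F$ embeds in $A$, and $|G_\tau|\le q^{N^2}$.

By Lemma \ref{lem:lat} (3), the simplices of a given type form finitely many $G(\mathbb A)$-orbits, with compact open stabilizers. The quotient $G\backslash G(\mathbb A)$ has finite volume \cite{Har69}. So the sum of $1/|G_\tau|$ over all $G$-orbits of simplices of this type converges, and the lemma follows.
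\end{proof}

Let $\Delta$ be the \emph{Tits building}, i.e.\ the poset of nonzero proper $D$-subspaces of $V$, ordered by reverse inclusion. It is empty if $m=1$.

\begin{lem}\label{lem:sing}
If $z\in\HH_i(G)$ and $\bar z=0$, then $z$ lies in the image of $\HH_i^G(\Delta)\to\HH_i(G)$.
\end{lem}

\begin{proof}
The terms of $C(X)/C^{\mathrm{sing}}$ are projective $\F_p[G]$-modules, so the hyperhomology of this complex is $\HH_\bullet(\Cb)$. Hence $z$ comes from the hyperhomology of $C^{\mathrm{sing}}$.

For a group $H$, let $\cP(H)$ be the poset of nontrivial finite $p$-subgroups of $H$. We use the theorem of Brown and Webb: if $H$ is finite and $p$ divides $|H|$, then $\HH^H_\bullet(\cP(H))\to\HH_\bullet(H)$ is an isomorphism (see \cite{Web,Dwy}). Consider the double complex
\[
Z=\bigoplus_\tau\ \tau\otimes C(\cP(G_\tau))\ \subset\ C(X)\otimes C(\cP(G)).
\]
By that theorem and Shapiro's lemma, the projection $Z\to C^{\mathrm{sing}}$ induces an isomorphism on hyperhomology. So $z$ comes from $Z$, and hence, by the other projection, from $\HH_i^G(\cP(G))$. Finally, a nontrivial finite $p$-subgroup $P$ of $G$ has a nonzero proper fixed space $V^P$. The assignment $P\mapsto V^P$ is a map of $G$-posets $\cP(G)\to\Delta$.
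\end{proof}

\section{Some counting modulo $p$}\label{sec:count}

In this section we construct the Hecke operators, and the chain map which counts non-invertible elements. Both constructions depend on the same congruence.

\subsection{Envelopes}

\begin{lem}\label{lem:sub}
Let $T$ be a $\cD$-module of finite length, and let $0\le B\le\ell(T)$. The number of submodules $T'\subset T$ with $\ell(T')=B$ is congruent to $1$ modulo $p$.
\end{lem}

\begin{proof}
We may assume that $T$ is supported at a single place. There is then only one simple module $S$, up to isomorphism. If $T\ne0$, its maximal submodules are the points of the projective space of $\Hom_\cD(T,S)$ over the finite field $\End_\cD(S)$. Their number is $\equiv1\pmod p$. By induction, the number of composition series of any such module is $\equiv1$.

Each composition series of $T$ contains exactly one submodule $T'$ of the given length. The series through a given $T'$ correspond to pairs of composition series of $T'$ and $T/T'$, so their number is $\equiv1$. The lemma follows.
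\end{proof}

Let $Y$ be the set of pairs $(E,d)\in X\times\Div$, ordered by
\[
(E,d)\le(E',d')\quad\Longleftrightarrow\quad E\subset E'\ \text{ and }\ \ell(E'/E)\le d'-d .
\]
The group $G$ acts on $Y$ through the first factor. We have maps of $G$-posets
\[
\mathrm{pr}:Y\to\Div,\ (E,d)\mapsto d,\qquad \iota_B:X\to Y,\ E\mapsto(E,\delta(E)+B),
\]
where $B$ is any divisor.

\begin{defi}
Let $y=\big((E_0,d_0),\dots,(E_i,d_i)\big)$ be a simplex of $Y$, and let $\varphi\in A$. A \emph{$\varphi$-envelope} of $y$ is a simplex $(E'_0,\dots,E'_i)$ of $X$, of type $(d_0,\dots,d_i)$, such that $\varphi E_j\subset E'_j$ for all $j$.
\end{defi}

\begin{lem}\label{lem:env}
Let $y$ be as above, with $i\ge1$, and let $0\le j\le i$. Suppose that $\varphi$ is not invertible, or that $\varphi=1$ and $\delta(E_0)\le d_0$. Let $\tau'$ be a $\varphi$-envelope of $\partial_jy$. Then the number of $\varphi$-envelopes $\tau$ of $y$ with $\partial_j\tau=\tau'$ is finite and congruent to $1$ modulo $p$.
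\end{lem}

\begin{proof}
The lattices $E'_l$ with $l\ne j$ are given, and we must count the choices for $E'_j$. In each case we reduce to Lemma \ref{lem:sub}.

Suppose first that $j\ge1$, and put $E''=E'_{j-1}+\varphi E_j$. Since $E''/E'_{j-1}$ is a quotient of $E_j/E_{j-1}$, we have
\[
\delta(E'')\le d_{j-1}+\ell(E_j/E_{j-1})\le d_j .
\]
Put $B=d_j-\delta(E'')\ge0$. If $j<i$, the choices correspond to the submodules of length $B$ in $E'_{j+1}/E''$. This module has length $d_{j+1}-\delta(E'')\ge B$. If $j=i$, they correspond to the submodules of length $B$ in $E''(B)/E''$, which also has length at least $B$.

Now suppose that $j=0$, and put $B=d_1-d_0\ge0$. We must count the sublattices of colength $B$ in $E'_1$ which contain $\varphi E_0$. If $\varphi=1$, these correspond to the submodules of colength $B$ in $E'_1/E_0$, a module of length $d_1-\delta(E_0)\ge B$. If $\varphi$ is not invertible, they correspond to the submodules of colength $B$ in
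\[
T=E'_1/\big(E'_1(-B)+\varphi E_0\big).
\]
Let $Q$ be the image of $E'_1$ in the nonzero space $V/\varphi V$. Then $T$ maps onto $Q/Q(-B)$, so $\ell(T)\ge B$.
\end{proof}

\subsection{The operators $K_B$}

For a divisor $B\ge0$ and a simplex $\sigma$ of $X$, let $K_B(\sigma)\in C(X)$ be the sum of all $1$-envelopes of $\iota_B(\sigma)$. Explicitly,
\[
K_B(E_0,\dots,E_i)=\sum(E'_0\subset\dots\subset E'_i),
\]
where the sum is over the simplices with $E_j\subset E'_j$ and $\ell(E'_j/E_j)=B$ for all $j$.

\begin{prop}\label{prop:hecke}
$K_B$ is a $G$-equivariant chain map $C(X)\to C(X)$. It induces the identity on $\HH^G_\bullet(X)=\HH_\bullet(G)$.
\end{prop}

\begin{proof}
Equivariance is clear, and Lemma \ref{lem:env} says that $\partial_jK_B=K_B\partial_j$. By Lemma \ref{lem:sub}, applied to $E(B)/E$, the map $K_B$ commutes with the augmentation $C(X)\to\F_p$. This augmentation is a quasi-isomorphism.
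\end{proof}

For $i$-simplices $\sigma=(E_j)$ and $\tau=(E'_j)$ of $X$ we put
\[
\Hom(\sigma,\tau)=\bigcap_j\Hom(E_j,E'_j).
\]
If $\delta(\tau)=\delta(\sigma)+B$, then Lemma \ref{lem:lat} (1) shows that $\Nrd$ maps $\Hom(\sigma,\tau)$ into $L(B)$.

\begin{lem}\label{lem:kernel}
Let $B\ge0$ and $f\in L(B)\setminus\{0\}$. For any simplex $\sigma$ of $X$, the image of $\an fK_{B+\dv f}(\sigma)$ in $\Cb$ is
\[
\sum_{[\tau]}\frac{\#\{\varphi\in\Hom(\sigma,\tau)\mid\Nrd(\varphi)=f\}}{|G_\tau|}\,[\tau],
\]
where the sum is over the orbits of regular simplices of type $\delta(\sigma)+B$.
\end{lem}

\begin{proof}
Choose $g\in A^\times$ with $\Nrd(g)=f$. If $\sigma'$ is a term of $K_{B+\dv f}(\sigma)$, then $g\sigma'$ has type $\delta(\sigma)+B$, by Lemma \ref{lem:lat} (1). The terms with $g\sigma'\in G\tau$ are exactly the simplices $\varphi^{-1}\tau$, where $\varphi\in\Hom(\sigma,\tau)$ and $\Nrd(\varphi)=f$. Such a simplex determines $\varphi$ up to left multiplication by $G_\tau$.
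\end{proof}

\subsection{The map $\kappa$}

We now define the operator which corresponds to $f=0$. Let $y$ be a simplex of $Y$, and let $\tau$ be a simplex of $X$ of type $\mathrm{pr}(y)$. Let $n(y,\tau)$ be the number of non-invertible $\varphi\in A$ for which $\tau$ is a $\varphi$-envelope of $y$. It is finite, and it depends only on the $G$-orbits of $y$ and $\tau$. We define maps $\kappa:C(Y)_G\to\Cb$ and $\kappa_0:C(\Div)\to\Cb$ by
\[
\kappa(y)=\sum_{[\tau]}\frac{n(y,\tau)}{|G_\tau|}\,[\tau],\qquad
\kappa_0(d)=\sum_{[\tau]}\frac1{|G_\tau|}\,[\tau].
\]
The sums are over the orbits of regular simplices of type $\mathrm{pr}(y)$ and $d$ respectively. They are finite by Lemma \ref{lem:fin}, and the denominators are prime to $p$.

\begin{lem}\label{lem:chain}
$\kappa$ and $\kappa_0$ are chain maps.
\end{lem}

\begin{proof}
Let $\tau'$ be a regular simplex of type $\partial_j\mathrm{pr}(y)$. Every simplex $\tau$ with $\partial_j\tau=\tau'$ is regular, because $G_\tau\subset G_{\tau'}$. Its $G_{\tau'}$-orbit has $|G_{\tau'}|/|G_\tau|$ elements. Hence the coefficient of $[\tau']$ in $\partial_j\kappa(y)$ is
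\[
\frac1{|G_{\tau'}|}\sum_\tau n(y,\tau),
\]
where $\tau$ runs over all simplices of type $\mathrm{pr}(y)$ with $\partial_j\tau=\tau'$. Summing first over $\tau$ for each fixed $\varphi$, and using Lemma \ref{lem:env}, we find that $\sum_\tau n(y,\tau)\equiv n(\partial_jy,\tau')\pmod p$. So $\partial_j\kappa=\kappa\partial_j$.

The same argument, with $\varphi=0$ only, applies to $\kappa_0$. Indeed, every simplex of $\Div$ has the form $\mathrm{pr}(y)$, and every simplex of that type is a $0$-envelope of $y$.
\end{proof}

\begin{prop}\label{prop:kappa}
For $i>0$ the map $\kappa:\HH_i(C(Y)_G)\to\HH_i(\Cb)$ is zero.
\end{prop}

\begin{proof}
Fix a place $v$. The divisor $b=\ell(E(v)/E)$ does not depend on the lattice $E$. Define maps of $G$-posets $t,t':Y\to Y$ by
\[
t(E,d)=(E(v),d),\qquad t'(E,d)=(E(v),d+b).
\]
Then $\mathrm{id}\le t'$ and $t\le t'$. So $t$ induces the identity on $\HH_\bullet(C(Y)_G)$.

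Let $\eta\in C_i(Y)_G$ be a cycle. The types $\mathrm{pr}(y)$ of its finitely many simplices are not changed by $t$. By Lemma \ref{lem:fin}, only finitely many regular orbits $[\tau]$ have one of these types. For fixed lattices $E$ and $E'$ we have $\Hom(E(rv),E')=0$ when $r$ is large. So for large $r$, only $\varphi=0$ contributes to the numbers $n(t^ry,\tau)$, where $y$ is a simplex of $\eta$. This means that
\[
\kappa(t^r\eta)=\kappa_0(\mathrm{pr}(\eta)).
\]
But $C(\Div)$ is a resolution of $\F_p$, so the cycle $\mathrm{pr}(\eta)$ is a boundary. Hence $\kappa(t^r\eta)$ is a boundary, and so is $\kappa(\eta)$.
\end{proof}

\section{Reduction to the Tits building}\label{sec:key}

In this section we show that $\bar z=0$ for every homology class $z$ of positive degree. The first step is the following congruence.

\begin{prop}\label{prop:cong}
Let $i>0$ and $z\in\HH_i(G)$. There is an integer $c\ge1$ with the following property. For every divisor $B\ge0$, and every function $u:L(B)\to\F_p$ of degree at most $(p-1)(\dim L(B)-c)$, we have
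\[
\sum_{f\in L(B)\setminus\{0\}}u(f)\,\an f\bar z=0\quad\text{in }\HH_i(\Cb).
\]
\end{prop}

\begin{proof}
Let $\zeta\in C_i(X)_G$ be a cycle which represents the image of $z$. Write it as a linear combination of finitely many simplices. Let $\sigma=(E_j)$ be one of them, and let $\tau=(E'_j)$ be any simplex of type $\delta(\sigma)+B$. Then $\Hom(\sigma,\tau)$ contains $\Hom(E_i,E'_0)$. By Lemma \ref{lem:lat} (2) there is a constant $c'$, depending only on the chosen simplices, such that
\[
\dim\Hom(\sigma,\tau)\ge N\deg B-c'.
\]
Choose $c\ge1$ with $N(c-\dim\F_q)>c'$.

In coordinates over $\F_p$, the map $\Nrd:\Hom(\sigma,\tau)\to L(B)$ is given by polynomials of degree at most $N$. Hence, for $u$ as in the statement,
\[
\deg(u\circ\Nrd)\le N(p-1)(\deg B+\dim\F_q-c)<(p-1)\dim\Hom(\sigma,\tau).
\]
By Lemma \ref{lem:poly} (1), the sum of $u\circ\Nrd$ over $\Hom(\sigma,\tau)$ is zero. In other words,
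\[
\sum_{f\ne0}u(f)\cdot\#\{\varphi\in\Hom(\sigma,\tau)\mid\Nrd(\varphi)=f\}=-u(0)\,n(\iota_B\sigma,\tau)
\]
in $\F_p$. By Lemma \ref{lem:kernel}, this gives the identity of chains
\[
\sum_{f\in L(B)\setminus\{0\}}u(f)\,\an fK_{B+\dv f}(\zeta)=-u(0)\,\kappa(\iota_B\zeta)\quad\text{in }\Cb_i .
\]
By Proposition \ref{prop:hecke}, each $K_{B+\dv f}(\zeta)$ represents $\bar z$. By Proposition \ref{prop:kappa}, the right-hand side is a boundary.
\end{proof}

If $F^\times$ acted trivially on $\bar z$, we could take $u=1$ and conclude at once. In general the action of $F^\times$ on unstable homology is nontrivial; this is the main theme of \cite{HutRB}. Allowing polynomial weights $u$ takes care of it.

\begin{thm}\label{thm:key}
For every $i>0$ the map $\HH_i^G(\Delta)\to\HH_i(G)$ is surjective.
\end{thm}

\begin{proof}
By Lemma \ref{lem:sing} it is enough to show that $\bar z=0$ for all $z\in\HH_i(G)$. Suppose that $\bar z\ne0$. Then the annihilator of $\bar z$ in the commutative ring $\F_p[F^\times/(F^\times)^N]$ lies in a maximal ideal. Let $k$ be its residue field, and let $\chi:F^\times\to k^\times$ be the resulting character. Thus $\chi^N=1$ on $F^\times$. We extend $\chi$ to $F$ by putting $\chi(0)=0$.

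Let $c$ be as in Proposition \ref{prop:cong}, and choose $B\ge0$ with $h=\dim L(B)\ge Nc$. The proposition shows that $\sum_{f\in L(B)}u(f)\chi(f)=0$ for all $u$ of degree at most $(p-1)(h-c)$. By Lemma \ref{lem:poly} (2), the function $\chi$ on $L(B)$ has degree less than $(p-1)c$. Hence $\chi^N$ has degree less than $(p-1)h$, and its sum over $L(B)$ is zero by Lemma \ref{lem:poly} (1).

However, $\chi^N$ takes the value $1$ at every nonzero element of $L(B)$, and the value $0$ at $0$. Its sum is therefore $p^h-1=-1$. This is a contradiction.
\end{proof}

\section{The homology of $\SL_m(D)$}\label{sec:main}

\subsection{Preliminary results}

We will use Harder's theorem \cite{Har77} only for the split groups. It says that, for the ring $\mathcal O_S$ of $S$-integers in $F$, the group $\HH_i(\SL_n(\mathcal O_S),\Q)$ vanishes for $0<i<(n-1)|S|$. Passing to the limit over $S$ gives
\begin{equation}\label{eq:harder}
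\HH_i(\SL_n(F),\Q)=0\qquad\text{for all }n\text{ and all }i>0 .
\end{equation}

Suppose now that $m\ge2$. For a nonempty subset $I\subset\{1,\dots,m-1\}$, let $P_I\subset G$ be the stabilizer of the standard flag $(D^j)_{j\in I}$. Let $P_I=U_I\rtimes M_I$ be its Levi decomposition. The next lemma is of a standard kind (compare \cite{NS,Sch}).

\begin{lem}\label{lem:unip}
The projection $P_I\to M_I$ induces an isomorphism on homology with coefficients in $\F_p$ and in $\Q$.
\end{lem}

\begin{proof}
The group $U_I$ is a locally finite $p$-group, which settles the case of $\Q$. For $\F_p$ we must show that $\HH_\bullet(M_I,\HH_j(U_I))=0$ for $j>0$.

Let $m_1,m_2,\dots$ be the sizes of the blocks of $M_I$. Choose integers $w_1>w_2>\cdots$ with $\sum m_lw_l=0$. For $a\in F^\times$, let $\lambda(a)$ be the central element of $M_I$ which is the scalar $a^{w_l}$ on the $l$-th block. There is a number $w$ such that $U_I$ has a finite $\lambda(F^\times)$-stable central series with the following property: each quotient is an $F$-vector space on which $\lambda(a)$ acts as $a^{w'}$, for some $0<w'\le w$.

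The mod $p$ homology of an elementary abelian $p$-group $Q$ is $\bigwedge(Q)\otimes\Gamma(Q)$ if $p$ is odd, and $\Gamma(Q)$ if $p=2$, where $\Gamma$ denotes divided powers. So the Hochschild--Serre spectral sequences give $\HH_j(U_I)$ a finite filtration by $\lambda(F^\times)$-submodules, whose quotients are subquotients of modules
\[
Q_1\otimes_{\F_p}\dots\otimes_{\F_p}Q_r,\qquad 1\le r\le j .
\]
Here each $Q_l$ is a quotient of the central series.

Let $W\subset F$ be a finite subgroup with $\dim W>jw$. For $x$ in such a tensor product, the function $a\mapsto\lambda(a)x$, extended by zero at $a=0$, has degree at most $jw$ on $W$. By Lemma \ref{lem:poly} (1), the element
\[
s=-\sum_{a\in W\setminus\{0\}}\lambda(a)\in\F_p[M_I]
\]
annihilates $x$. Thus $s$ acts nilpotently on $\HH_j(U_I)$. On the other hand, $s$ is a combination of central group elements and has augmentation $1$, so it acts as the identity on $\HH_\bullet(M_I,\HH_j(U_I))$. These groups therefore vanish.
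\end{proof}

The group $G$ is transitive on the flags of each type. So $\HH^G_\bullet(\Delta)$, with any coefficients, is the homology of the homotopy colimit of the classifying spaces $BP_I$. The homomorphisms
\[
\nu_I:P_I\to(F^\times)^I,\qquad g\mapsto\big(\Nrd(g|_{D^j})\big)_{j\in I},
\]
are compatible with the inclusions of parabolic subgroups and with the coordinate projections. The homotopy colimit of the spaces $B(F^\times)^I$ is the join $J$ of $m-1$ copies of $BF^\times$. We obtain a map of spaces, which induces
\[
\pi:\HH^G_\bullet(\Delta,-)\to\HH_\bullet(J,-).
\]

The $\Zp$-module $F^\times_{(p)}=F^\times\otimes\Zp$ is free, and $\HH_\bullet(F^\times,\Zp)=\bigwedge^\bullet F^\times_{(p)}$. The K\"unneth formula for joins gives
\begin{equation}\label{eq:join}
\widetilde\HH_{i+m-2}(J,\Zp)=\bigoplus_{\substack{a_1+\dots+a_{m-1}=i\\ a_l\ge1}}\ {\textstyle\bigwedge^{a_1}}F^\times_{(p)}\otimes\dots\otimes{\textstyle\bigwedge^{a_{m-1}}}F^\times_{(p)} .
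\end{equation}
In particular, $\HH_\bullet(J,\Zp)$ is torsion-free.

\begin{lem}\label{lem:join}
Let $k$ be $\F_p$ or $\Q$. If $\SL_l(D)$ is $k$-acyclic for all $l<m$, then $\pi$ is an isomorphism with coefficients in $k$.
\end{lem}

\begin{proof}
The map $\nu_I$ factors through a surjection $M_I\to(F^\times)^I$ whose kernel is $\prod_l\SL_{m_l}(D)$, with all $m_l<m$. By the hypothesis and Lemma \ref{lem:unip}, every $\nu_I$ is an isomorphism on homology with coefficients in $k$. So is the induced map of homotopy colimits.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $F$ be a global field of characteristic $p$, and let $A$ be a central simple $F$-algebra. Then
\[
\HH_i(\SL_1(A),\F_p)=0\qquad\text{for all }i>0 .
\]
Equivalently, the groups $\HH_i(\SL_1(A),\Z)$, $i>0$, are uniquely $p$-divisible. For $A=M_n(F)$ they are torsion groups with no element of order $p$.
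\end{thm}

\begin{proof}
The second statement is equivalent to the first by the universal coefficient theorem, and the third then follows from \eqref{eq:harder}. We prove the first for $G=\SL_m(D)$, by induction on $m$. If $m=1$, then $\Delta$ is empty and Theorem \ref{thm:key} gives the result. So let $m\ge2$. By induction and Lemma \ref{lem:join}, $\pi$ is an isomorphism with coefficients in $\F_p$.

\emph{Step 1: comparison with the split group.} Let $G'=\SL_m(F)\subset G$, and let $\Delta'$ be its building. Extension of scalars maps $\Delta'$ to $\Delta$. Consider the composite
\begin{equation}\label{eq:comp}
\HH^{G'}_\bullet(\Delta',\Q)\longrightarrow\HH^G_\bullet(\Delta,\Q)\overset\pi\longrightarrow\HH_\bullet(J,\Q).
\end{equation}
On $\GL_j(F)\subset\GL_j(D)$ we have $\Nrd=\det^e$. So \eqref{eq:comp} is the map $\pi$ for $G'$, followed by the self-map of $J$ induced by $a\mapsto a^e$. The first of these is an isomorphism, by \eqref{eq:harder} and Lemma \ref{lem:join}. The second acts on \eqref{eq:join} as multiplication by $e^i$. Hence \eqref{eq:comp} is an isomorphism.

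\emph{Step 2: $\HH^G_\bullet(\Delta,\Zp)$ is torsion-free.} The mapping cone of $\pi$ is $\F_p$-acyclic, so its homology groups with coefficients in $\Zp$ are $\Q$-vector spaces. By Step 1, $\pi$ is rationally surjective. The map from $\HH_\bullet(J,\Zp)$ to the homology of the cone therefore has torsion image, and so it is zero. We obtain exact sequences
\begin{equation}\label{eq:ses}
0\to Q_i\to\HH^G_i(\Delta,\Zp)\overset\pi\to\HH_i(J,\Zp)\to0,
\end{equation}
in which each $Q_i$ is a $\Q$-vector space. The claim follows from \eqref{eq:join}.

\emph{Step 3: $\HH_\bullet(G,\Zp)$ is torsion-free.} An element of $\HH_i(G,\Zp)$ killed by $p$ is the Bockstein of a class in $\HH_{i+1}(G,\F_p)$. By Theorem \ref{thm:key}, this class comes from $\HH^G_{i+1}(\Delta,\F_p)$. There the Bockstein vanishes, by Step 2.

\emph{Step 4: conclusion.} Let $i>0$. By Step 2, every class in $\HH_i^G(\Delta,\F_p)$ is the reduction of a class $y\in\HH^G_i(\Delta,\Zp)$. Let $x$ be the image of $y$ in $\HH_i(G,\Zp)$. By Theorem \ref{thm:key}, it is enough to show that $x$ is divisible by $p$.

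By Step 1 and \eqref{eq:ses}, there is an integer $r\ge1$ with $ry=y'+y''$, where $y'$ comes from $\HH_i^{G'}(\Delta',\Zp)$ and $y''\in Q_i$. The image of $y'$ in $\HH_i(G,\Zp)$ comes from $\HH_i(G',\Zp)$. It is torsion by \eqref{eq:harder}, and hence zero by Step 3. Since $Q_i$ is divisible, it follows that $rx=rpx'$ for some $x'\in\HH_i(G,\Zp)$. By Step 3 again, $x=px'$.
\end{proof}

\begin{rem}
When $A$ is a division algebra the theorem follows from Theorem \ref{thm:key} alone, and Harder's theorem is not needed.
\end{rem}

\section{Applications}\label{sec:app}

A field of transcendence degree one over $\F_p$ is a filtered union of global fields, and group homology commutes with filtered unions. So Theorem \ref{thm:main} applies to $\SL_n$ of any such field.

\begin{cor}\label{cor:gl}
Let $F$ be a field of transcendence degree one over $\F_p$, and let $n\ge1$. Then $\SL_n(F)$ is $\Zp$-acyclic, and the determinant induces an isomorphism
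\[
\HH_\bullet(\GL_n(F),\Zp)\cong{\textstyle\bigwedge^\bullet}(F^\times\otimes\Zp).
\]
If $F$ is perfect, then $\GL_n(F)$ is $\F_p$-acyclic.
\end{cor}

\begin{proof}
The first statement has just been noted. The second follows from the Hochschild--Serre spectral sequence, since $F^\times$ has no $p$-torsion. If $F$ is perfect, then $F^\times$ is uniquely $p$-divisible.
\end{proof}

\begin{rem}
Letting $n$ tend to infinity, we see that the simply connected space $B\SL(F)^+$ is $\Zp$-acyclic. This recovers the known fact that $K_i(F)\otimes\Zp=0$ for $i\ge2$, without the use of \cite{GL}.
\end{rem}

Let $\St_n=\widetilde\HH_{n-2}(\Delta,\Z)$ be the Steinberg module of $\SL_n(F)$.

\begin{cor}\label{cor:st}
Let $F$ be a global field of characteristic $p$, and let $n\ge2$. For all $i\ge0$,
\[
\HH_i(\SL_n(F),\St_n\otimes\Zp)\cong\bigoplus_{\substack{a_1+\dots+a_{n-1}=i\\ a_l\ge1}}\ {\textstyle\bigwedge^{a_1}}F^\times_{(p)}\otimes\dots\otimes{\textstyle\bigwedge^{a_{n-1}}}F^\times_{(p)} .
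\]
\end{cor}

\begin{proof}
By the Solomon--Tits theorem, the reduced homology of $\Delta$ is concentrated in degree $n-2$. Since $G=\SL_n(F)$ is $\Zp$-acyclic, the left-hand side is the kernel of
\[
\HH^G_{i+n-2}(\Delta,\Zp)\to\HH_{i+n-2}(G,\Zp).
\]
By Lemma \ref{lem:join}, $\pi$ is an isomorphism with coefficients in $\F_p$ and in $\Q$, and hence in $\Zp$. The result now follows from \eqref{eq:join}.
\end{proof}

Suslin asked whether the natural map $\HH_3(\SL_2(F),\Z)_{F^\times}\to K_3^{\mathrm{ind}}(F)$ is an isomorphism (see \cite[Section 4]{Sah}). For infinite fields it is surjective \cite{HT}, and it is an isomorphism after inverting $2$ \cite{Mir}.

\begin{cor}\label{cor:two}
Let $F$ be a field of transcendence degree one over $\F_2$. Then $\HH_i(\SL_2(F),\Z)=\HH_i(\SL_2(F),\Z[\frac12])$ for all $i>0$, and
\[
\HH_3(\SL_2(F),\Z)_{F^\times}\cong K_3^{\mathrm{ind}}(F).
\]
\end{cor}

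\begin{proof}
The groups $\HH_i(\SL_2(F),\Z)$ with $i>0$ are torsion and have no element of order $2$. The same is then true of their quotients. So both sides of Suslin's map are unchanged when $2$ is inverted.
\end{proof}

\begin{rem}\label{rem:sharp}
The theorem does not extend to other primes, or to all fields of characteristic $p$. For odd primes different from $p$ the group $\HH_3(\SL_2(F),\Z)$ can have infinite torsion, by \cite{HutRB}. For $F=\F_p(s,t)$ the symbol $\{s,t\}$ is nonzero in $K_2(F)/p$, since $d\log s\wedge d\log t\ne0$, and so $\HH_2(\SL_n(F),\F_p)\ne0$ for all $n\ge2$.

It is natural to ask whether $\GL_n(F)$ is $\F_p$-acyclic for every infinite perfect field of characteristic $p$. Our proof uses the finiteness of the residue fields in Lemma \ref{lem:sub}, and the Riemann--Roch theorem for curves in Proposition \ref{prop:cong}. It says nothing in higher transcendence degree. We also do not know whether Theorem \ref{thm:main} holds for the simply connected groups which are not inner forms of $\SL_n$.
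\end{rem}

\end{document}
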